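\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lmm}[thrm]{Lemma}
\newtheorem{prpstn}[thrm]{Proposition}
\newtheorem*{cnjctr}{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Sf}{\mathfrak{S}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\bfr}{\mathfrak{b}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\ef}{\mathfrak{e}}
\newcommand{\nf}{\mathfrak{n}}
\newcommand{\pf}{\mathfrak{p}}
\newcommand{\qf}{\mathfrak{q}}
\newcommand{\wA}{w_{\mathcal A}}
\newcommand{\wB}{w_{\mathcal B}}
\begin{document}
\title{Primes represented by $x^3+2y^3$ with $y$ small}
\author{Claude}
\date{Autonomous unpublished manuscript}
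\begin{abstract}
We count the primes $x^3+2y^3$ with $1\le x\le X$ and $1\le y\le Y\le X$. We obtain the conjectured asymptotic formula when $Y\ge X^{8/9+\delta}$, and the correct order of magnitude when $Y\ge X^{7/10+\delta}$. The thinnest of these sets have about $T^{17/27}$ and $T^{17/30}$ elements up to $T$. Previously an asymptotic was known only at Heath-Brown's exponent $2/3$, and primes were known only above the exponent $43/67$.

The proof has two new ingredients. One is a Type II estimate in the whole range which the density of the set allows. The other is an estimate for sums with two smooth variables, which gives an asymptotic in a range where Type I and Type II information is known to be insufficient.
\end{abstract}
\maketitle

\section{Introduction}
No non-linear polynomial in one variable is known to take infinitely many prime values. The simplest cubic case is the following conjecture of Hardy and Littlewood, in which $\nu_p$ is the number of solutions of $n^3\equiv2\pmod p$.

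\begin{cnjctr}
As $X\to\infty$ we have
\[\#\{1\le x\le X:\ x^3+2\text{ prime}\}\sim\frac{X}{3\log X}\prod_p\Bigl(1-\frac{\nu_p-1}{p-1}\Bigr).\]
\end{cnjctr}

The main obstacle is sparsity. Let us say that a set has \emph{exponent} $c$ if it has about $T^c$ elements up to $T$. Friedlander and Iwaniec \cite{FI} counted the prime values of $x^2+y^4$, which has exponent $3/4$, and Heath-Brown \cite{HB} counted those of $x^3+2y^3$, which has exponent $2/3$. Maynard \cite{May} treated incomplete norm forms of every degree, with an asymptotic down to exponent $3/4$ and, for pure fields, a lower bound down to $15/22$.

The exponent $2/3$ is a double barrier. The argument of \cite{May} gives no Type II range at all below it. Moreover, Ford and Maynard \cite[Theorem 2.2]{FM} have shown that below $2/3$ even the widest Type I and Type II ranges which the density allows do not imply an asymptotic formula. We pass this barrier for the sets which lie between Heath-Brown's theorem and the conjecture above.

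\begin{thrm}\label{thm:A}
Let $\delta>0$. Uniformly for $X^{8/9+\delta}\le Y\le X$ we have, as $X\to\infty$,
\[\#\{1\le x\le X,\ 1\le y\le Y:\ x^3+2y^3\text{ prime}\}=(\Sf+o(1))\frac{XY}{3\log X},\]
where $\Sf=\prod_p(1-(\nu_p-1)/p)>0$.
\end{thrm}

\begin{thrm}\label{thm:B}
Let $\delta>0$. If $X$ is large in terms of $\delta$ and $X^{7/10+\delta}\le Y\le X$, then
\[\#\{1\le x\le X,\ 1\le y\le Y:\ x^3+2y^3\text{ prime}\}\asymp\frac{XY}{\log X}.\]
In particular, there are infinitely many primes $x^3+2y^3$ with $1\le y\le x^{7/10+\delta}$.
\end{thrm}

Theorem \ref{thm:A} reaches every exponent above $17/27=0.629\ldots$, and Theorem \ref{thm:B} every exponent above $17/30=0.566\ldots$.

The closest earlier result is due to Li \cite{Li}. He proved the estimate of Theorem \ref{thm:B} for $Y=X^{1-\gamma}$ with $\gamma<5/67$, that is, for exponents above $43/67=0.641\ldots$. No asymptotic was known for any $\gamma>0$. In this notation our theorems allow $\gamma<1/9$ and $\gamma<3/10$, so the asymptotic holds in a wider range than the earlier lower bound. For comparison, in the analogous problem for $x^2+y^2$ with $y$ small, Ricci \cite{Ric} obtained an asymptotic down to exponent $7/10$, and Harman and Lewis \cite{HL} a lower bound at exponent $0.619$.

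Li's Type II estimate covers factors of norm between $X^{1+\gamma}$ and $X^{3(1-\gamma)/2}$, and it requires the coefficients to be equidistributed in certain small regions. Ours covers the whole range from $X^{1+\gamma}$ to $X^{2-\gamma}$, including the middle, and it needs equidistribution only on average and only for the longer factor.

We note what is not achieved. Our sets are thin because $y$ is restricted, so we do not exhibit a form which is thinner than $x^3+2y^3$ with all its variables of the same size. We treat only the field $\mathbb Q(\sqrt[3]2)$. We also use Siegel's theorem, so the error terms are ineffective.

\section{Outline of the proof}
This section is only a guide. Put $\omega=\sqrt[3]2$ and $D=X/Y$. As in \cite{HB} and \cite{May}, we compare the ideals $(x+y\omega)$ with all ideals of similar norm. The geometry of numbers gives a Type I estimate of level almost $XY$.

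The Type II sums run over pairs $\alpha,\beta$ with $\alpha\beta=x+y\omega$. Li split these sums into narrow regions, and the shape of the regions is decisive. The box
\[\{\xi_0+\xi_1\omega+\xi_2\omega^2:\ |\xi_j|\le D^{-j}\}\]
is closed under multiplication up to a constant, and $(x+y\omega)/X$ lies in a bounded dilate of it. So if $\beta$ lies in a multiplicative translate of this box, then $\alpha$ lies in the inverse translate. When both are rescaled to cubes, the vanishing of the coefficient of $\omega^2$ in $\alpha\beta$ becomes the equation $u\cdot v=0$ between a lattice and a multiple of its dual. This is the situation of Heath-Brown's paper with $X/D^2$ in place of $X$, and nothing has been lost. The lattice varies with the translate, but it is rarely skewed.

We then follow Heath-Brown in using Cauchy--Schwarz, the cross product and the large sieve. We first localize $\beta$ a little further, a device suggested in a remark in \cite{May}, and this lets us include the middle of the range. The argument needs equidistribution of the shorter factor. A duality argument moves this requirement to the longer factor, where it follows from a mean value theorem and the Weyl bound for Hecke $L$-functions as long as $D^5<X^{3/2}$. This is the source of the exponent $7/10$.

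For an asymptotic we must also treat products of three factors of norm near $X$. Heath-Brown's identity lets us assume that two of them are smooth. We detect the vanishing coefficient with the delta symbol of Duke, Friedlander and Iwaniec \cite{DFI}. For each modulus this produces about $XD$ Hecke characters, of conductor about $(XD)^{3/2}$. The functional equation shortens the smooth sums enough for their fourth moments to be used, and the resulting saving is $X^{1/4}D^{-9/4}$. This is the source of the exponent $8/9$.

\section{Notation}
We fix $\delta>0$ and assume throughout that $1\le D=X/Y\le X^{3/10-\delta}$. The number $\epsilon>0$ is fixed and small in terms of $\delta$. Implied constants may depend on $\delta$ and $\epsilon$, except in exponents written $O(\epsilon)$. A quantity is \emph{negligible} if it is $O_C(XY(\log X)^{-C})$ for every $C$. A \emph{cutoff} is a smooth function supported in a fixed compact subset of $(0,\infty)$, with each derivative bounded independently of $X$.

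Let $K=\mathbb Q(\omega)$. Its ring of integers $\Oc=\Z[\omega]$ has class number one, and we always choose generators of positive norm. We write elements of $K_\R=K\otimes\R$ as $\xi=\xi_0+\xi_1\omega+\xi_2\omega^2$, and put
\[\langle\alpha,\beta\rangle=(\alpha\beta)_2=\alpha_0\beta_2+\alpha_1\beta_1+\alpha_2\beta_0,\qquad |\xi|_D=\max_jD^j|\xi_j|.\]
The lattice $\Oc$ is self-dual for this pairing, and multiplying out shows that
\begin{equation}\label{eq:ring}
|\xi\xi'|_D\le5|\xi|_D|\xi'|_D.
\end{equation}
Every $\xi$ of positive norm is $N(\xi)^{1/3}e^t$ with $t=t_1\omega+t_2\omega^2$. We regard $t$ as a point of $\R^2$, determined modulo a subgroup $\Gamma_0$. In the coordinates $u=N(\xi)$ and $t$, Lebesgue measure is a constant multiple of $du\,dt$. The $t$ for which $e^t$ is a unit form a lattice $\Gamma$, and we put $\T=\R^2/\Gamma$. Each ideal $\af$ then has an angle $t(\af)\in\T$.

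A \emph{character modulo $q$} is a Hecke character of the form
\[\chi((\alpha))=\chi_f(\alpha)e(m_1t_1+m_2t_2)\qquad(\alpha=N(\alpha)^{1/3}e^t),\]
where $\chi_f$ is a character of $(\Oc/q\Oc)^\times$. For each $\chi_f$ the admissible \emph{frequencies} $m\in\R^2$ form a coset of the dual lattice $\Gamma^*$. The character is \emph{principal} if $\chi_f=1$ and $m=0$, and otherwise its $L$-function is entire. Let $\Fc(L)$ be the family of characters with $q\le L$, $|m_1|\le LD$ and $|m_2|\le LD^2$.

Put $z=\exp((\log X)^{3/4})$, $\Ec=\exp(-(\log X)^{1/5})$ and $\Pi=\prod_{p\le z}(1-1/p)$. An ideal is \emph{rough} if its norm has no prime factor $p\le z$, and $r$ is the indicator function of rough ideals. An ideal is \emph{primitive} if no integer greater than $1$ divides it. A function on ideals is \emph{divisor-bounded} if it is $\ll(\tau(\nf)\log X)^{O(1)}$. For a function $a$ supported on ideals of norm $\asymp A$, and for real $s$, we write
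\[\|a\|_p=\Bigl(\frac1A\sum_\af|a(\af)|^p\Bigr)^{1/p},\qquad \hat a(\chi,s)=\sum_\af a(\af)\chi(\af)N(\af)^{is}.\]

\section{Basic Estimates}
\begin{lmm}[Hecke $L$-functions]\label{lem:L}
Let $\chi$ be a non-principal character modulo $q$, of frequency $m$.

(i) For real $s$ and any $\kappa>0$ we have $L(1/2+is,\chi)\ll_\kappa q^{O(1)}(2+|m|+|s|)^{1/2+\kappa}$.

(ii) If $q\le(\log X)^C$, $|m|+|s|\le X$ and $z\le u\le X^4$, then
\[\sum_{N(\nf)\le u}\Lambda(\nf)\chi(\nf)N(\nf)^{is}\ll_C u(\log X)^{-C}.\]
\end{lmm}
\begin{proof}
Part (i) is the cubic case of S\"ohne's Weyl bound \cite{Soh}. By Coleman \cite{Col}, the $L$-functions in (ii) have no zeros of height $O(X)$ within $c(\log X)^{-2/3}(\log\log X)^{-1/3}$ of the line $\Re=1$, apart from a possible real zero of a real character. That zero is controlled by Siegel's theorem, so (ii) follows from the explicit formula.
\end{proof}

\begin{lmm}[Rough ideals]\label{lem:rough}
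Fix $0<\kappa<1/2$. Let $\lambda(\ef)=\mu(\ef)$ if $N(\ef)\le X^\kappa$ and $N(\ef)$ has no prime factor above $z$, and let $\lambda(\ef)=0$ otherwise. Call an ideal \emph{exceptional} if it is rough but not primitive, or if it has a divisor at which $r\ne\lambda*1$.

(i) We have $\sum_{x\asymp X,\,y\asymp Y}\tau((x+y\omega))^C\ll_C XY(\log X)^{O_C(1)}$.

(ii) The exceptional ideals form a proportion $O(\Ec^{20})$ of the ideals of norm at most $P$, for any $P$, and also of the ideals $(x+y\omega)$ with $x\asymp X$, $y\asymp Y$.

(iii) For $X^{1/2}\le u\le X^4$ we have $\sum_{N(\nf)\le u}r(\nf)=\Pi u+O(u\Ec^2)$.

(iv) Let $L$ be a fixed power of $\log X$ and let $\chi\in\Fc(L)$ be non-principal. If $g$ is supported on $u\asymp P$ and $u^jg^{(j)}(u)\ll_jX^{o(1)}$ for all $j\ge0$, then
\[\sum_\nf(\lambda*1)(\nf)\chi(\nf)g(N(\nf))\ll P^{1/2}DX^\kappa.\]
\end{lmm}
\begin{proof}
Let $\Lc_\df=\{(x,y)\in\Z^2:\df\mid x+y\omega\}$. If $k$ is the largest integer dividing $\df$, then the coefficients of $\omega^2$ in elements of $\df$ fill $k\Z$. Hence
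\begin{equation}\label{eq:index}
[\Z^2:\Lc_\df]=N(\df)/k.
\end{equation}
By \cite[Lemma 4.4]{HB}, $\tau((x+y\omega))^C\ll\tau(\df)^{O_C(1)}$ for some divisor $\df$ of norm at most $X^{1/2}$. For such $\df$ there are $O(XY/[\Z^2:\Lc_\df])$ pairs in $\Lc_\df$, and (i) follows.

An exceptional ideal is divisible either by an integer greater than $z$, or by a squarefree $\df$ with $X^\kappa<N(\df)\le X^\kappa z^3$ whose norm has no prime factor above $z$. The first case has proportion $O(1/z)$. The second has proportion $O(\exp(-c(\log X)^{1/4}))$, by \eqref{eq:index} and Rankin's trick with exponent $1/\log z$. This gives (ii). Part (iii) follows from (ii) with $\kappa$ small, Weber's ideal counting theorem and the Prime Ideal Theorem. For (iv), Mellin inversion and Lemma \ref{lem:L}(i) bound the contribution of each $\ef$ by $(P/N(\ef))^{1/2}DX^{o(1)}$.
\end{proof}

By Cauchy--Schwarz, a divisor-bounded function supported on exceptional ideals has $\|\cdot\|_6\ll\Ec$, and its sum over $x\asymp X$, $y\asymp Y$ is $O(XY\Ec)$.

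\begin{lmm}[Primitive cofactors]\label{lem:degree}
Let $\af$ be primitive with $N(\af)\ll XY$. Then there are $O(XY/N(\af))$ pairs $x\ll X$, $y\ll Y$ such that $(x+y\omega)=\af\bfr$ with $\bfr$ primitive.
\end{lmm}
\begin{proof}
Such a pair is a primitive vector of $\Lc_\af$. A plane lattice $\Lc$ has $O(1+S/\det\Lc)$ primitive vectors in a symmetric convex set of area $S$. Now use \eqref{eq:index}.
\end{proof}

\begin{lmm}[Skewed lattices are rare]\label{lem:skew}
Let $\Omega\subset K_\R$ be a symmetric convex body of volume $\asymp\rho^3$. For $t\in\T$, let $n(t)$ be the number of non-zero points of $\Oc$ in $e^t\Omega$, and let $Z_1(t)\le Z_2(t)\le Z_3(t)$ be the successive minima of $\Oc$ with respect to $e^t\Omega$. Then $Z_1(t)\le\eta/\rho$ on a set of measure $O(\eta^3)$, and
\[\int_\T n(t)\,dt\ll\rho^3,\qquad\int_\T n(t)^{5/2}\,dt\ll\rho^3+\rho^{15/2}.\]
\end{lmm}
\begin{proof}
Let $m(u)$ be the measure of $\{t\in\R^2/\Gamma_0:u^{1/3}e^t\in\Omega\}$. Unfolding the units gives $\int n=2\sum_\nf m(N(\nf))$. The function $m$ is non-increasing and there are $O(u)$ ideals of norm at most $u$, so this is $\ll\int_0^\infty m\ll\rho^3$. Applying this to $(\eta/\rho)\Omega$ gives the claim about $Z_1$.

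The polar body of $e^t\Omega$ is $e^{-t}\Omega^\circ$, which has volume $\asymp\rho^{-3}$ and first minimum $\asymp1/Z_3$. So $Z_3\ge1/(\eta\rho)$ also holds on a set of measure $O(\eta^3)$. Minkowski's second theorem gives
\[n(t)\ll\mathbf 1_{Z_1\le1}Z_1^{-1}+\rho^3Z_3+\rho^3.\]
The $5/2$-th powers of these terms have integrals $O(\rho^3)$, $O(\rho^5)$ and $O(\rho^{15/2})$.
\end{proof}

\begin{lmm}[Mean value theorem]\label{lem:mean}
Let $a$ be supported on ideals of norm $\asymp A$. Let $\chi$ run over the characters with a given $\chi_f$ and with frequency in a given box with sides $D$ and $D^2$. Then
\[\sum_\chi|\hat a(\chi,s)|^2\ll(A^2+AD^3)\|a\|_6^2.\]
In particular, the sum over $\Fc(L)$ is $\ll L^6(A^2+AD^3)\|a\|_6^2$.
\end{lmm}
\begin{proof}
After absorbing $N(\af)^{is}$ and one of the characters into $a$, we are summing over the characters $e(m\cdot t(\af))$ with $m\in\Gamma^*$ and $|m_j|\le D^j$. We use Gallagher's argument \cite{Gal}. Let $G(t)$ be the sum of $a(\af)$ over the ideals with $t(\af)=t+h$ and $|h|_D\le c$, where $c$ is a small constant. By Parseval's identity our sum is $\ll D^6\int_\T|G|^2$. By \eqref{eq:ring} these ideals have generators in $e^t\Omega$, where $\Omega=\{|\xi|_D\ll A^{1/3}\}$ has volume $\asymp\rho^3=A/D^3$. H\"older's inequality and Lemma \ref{lem:skew} give
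\[\int_\T|G|^2\ll\Bigl(\int_\T n^{5/2}\Bigr)^{2/3}\bigl(\rho^3\|a\|_6^6\bigr)^{1/3}\ll(\rho^3+\rho^6)\|a\|_6^2.\qedhere\]
\end{proof}

\section{Initial Manipulations}
Fix non-negative cutoffs $W_1,W_2$, neither identically zero. For $x>0$ put
\[W(x,y)=W_1\Bigl(\frac{x^3+2y^3}{X^3}\Bigr)W_2\Bigl(\frac{Dy}x\Bigr),\qquad\wA(\nf)=\sum_{(x+y\omega)=\nf}W(x,y),\]
with $W=0$ for $x\le0$. Then $W$ is supported on $x\asymp X$, $y\asymp Y$, its integral $I$ is $\asymp XY$, and $\wA\ll1$.

\begin{prpstn}\label{prop:main}
For large $X$ we have $\sum_\pf\wA(\pf)\ge\Sf I/(300\log X)$. If $D\le X^{1/9-\delta}$, then $\sum_\pf\wA(\pf)=(\Sf+o(1))I/(3\log X)$.
\end{prpstn}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B} assuming Proposition \ref{prop:main}]
Prime ideals of degree greater than one contribute $O(X^{3/2})$, so the proposition counts prime values of $x^3+2y^3$ with weight $W$. Choosing $W$ supported in $[1,X]\times[1,Y]$ gives the lower bound in Theorem \ref{thm:B}. An upper bound sieve gives the upper bound. It also shows that, for fixed $\eta>0$, the pairs with $x\le\eta X$ or $y\le\eta Y$ contribute $O(\eta XY/\log X)$ primes. A fine smooth partition of unity in the variables $(x^3+2y^3)/X^3$ and $Dy/x$ approximates the rest of the box from above and below by $O_\eta(1)$ weights $W$. Theorem \ref{thm:A} follows on letting $\eta\to0$.
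\end{proof}

\section{Sieve Decomposition}
\subsection{Initial setup}
Define $w_0$ by requiring $\int w_0(u)h(u)\,du=\iint W(x,y)h(x^3+2y^3)\,dx\,dy$ for all $h$. By homogeneity, $w_0(u)$ is $Y/X^2$ times a cutoff in $u/X^3$. We put
\[\wB(\nf)=\Sf w_0(N(\nf)),\qquad w=\wA-\wB.\]

A \emph{sequence at scale $A$} is a function $a$ on the rough ideals of norm $\asymp A$ such that $\|a\|_p\ll(\log X)^{O_p(1)}$ for every $p$. We call it \emph{uniform} if
\begin{equation}\label{eq:uniform}
\sup_{|s|\le L}\ \sum_{\chi\in\Fc(L)}|\hat a(\chi,s)|^2\ll\frac{A^2}L
\end{equation}
whenever $L$ is a fixed power of $\log X$. We call it \emph{regular} if this holds with the principal characters omitted. Taking a larger $L$ shows that the saving can be any power of $\log X$. Suppose that $A\ge D^3$. Then by Lemma \ref{lem:mean} and Mellin inversion, both properties survive multiplication by a cutoff in $N(\af)/A$. They also survive the addition of a function with $\|\cdot\|_6\ll\Ec^c$, for any fixed $c>0$.

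\subsection{Key propositions}
\begin{prpstn}[Type I sums]\label{prop:I}
Let $b$ be a divisor-bounded sequence at scale $B\ll X^{1-\epsilon}Y$, and let $|g(u)|+u|g'(u)|\ll1$. Then
\[\sum_{\af,\bfr}w(\af\bfr)g(N(\af))r(\af)b(\bfr)\ll XY\Ec^{1/2}.\]
\end{prpstn}

\begin{prpstn}[Type II sums]\label{prop:II}
Let $a,b$ be divisor-bounded sequences at scales $A,B$, where
\begin{equation}\label{eq:range}
AB\asymp X^3,\qquad X^{1+\epsilon}D\ll B\ll A.
\end{equation}
If $a$ is regular, then $\sum_{\af,\bfr}w(\af\bfr)a(\af)b(\bfr)$ is negligible.
\end{prpstn}

\begin{prpstn}[Regular sequences]\label{prop:reg}
Let $X^{3/2}\ll A\ll X^3$, and let $P\ge X^c$ for some fixed $c>0$. Let $f(\nf)=V(N(\nf)/P)f_0(\nf)$ with $V$ a cutoff. Suppose that $f_0=r$, or that $f_0=\mu r$ and $P\le X^{1/2}$, or that $f_0$ is the indicator function of the prime ideals. Then $f*a'$ is regular for every divisor-bounded sequence $a'$ at scale $A/P$.
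\end{prpstn}

\begin{prpstn}[Two smooth variables]\label{prop:two}
Let $D\le X^{1/9-\delta}$. Let $P_1,P_2,B\ll X^{1+\epsilon}D$ with $P_1P_2B\asymp X^3$, let $V_1,V_2$ be cutoffs, and let $b$ be a divisor-bounded sequence at scale $B$. Then
\[\sum_{\nf_1,\nf_2,\bfr}w(\nf_1\nf_2\bfr)\,b(\bfr)\prod_{i=1}^2r(\nf_i)V_i\Bigl(\frac{N(\nf_i)}{P_i}\Bigr)\]
is negligible.
\end{prpstn}

\begin{proof}[Proof of the asymptotic in Proposition \ref{prop:main} assuming Propositions \ref{prop:I}--\ref{prop:two}]
Let $\mu_0$ be a smooth truncation of $\mu$ which agrees with $\mu$ up to norm $X^{1/3}$ and vanishes beyond $2X^{1/3}$. On norms up to $X^{10/3}$, Heath-Brown's identity \cite{HBid} reads
\begin{equation}\label{eq:HB}
\Lambda=\sum_{j=1}^{10}(-1)^{j-1}\binom{10}j\mu_0^{*j}*\log N*1^{*(j-1)}.
\end{equation}
Multiply by the completely multiplicative function $r$ and make a smooth dyadic partition. Then $\sum w\Lambda r$ becomes a combination of $(\log X)^{O(1)}$ sums of $w$ against convolutions of at most $20$ factors. Each factor is a cutoff times $r$, or a cutoff times $\mu r$ at a scale $O(X^{1/3})$.

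Write the scales as $T^{u_i}$, where $T\asymp X^3$ is their product, and write $X^{1+\epsilon}D=T^\theta$. Then $1/3<\theta<2/5$. If some $u_i\ge\theta$, the sum is negligible by Proposition \ref{prop:I}. If a subsum of the $u_i$ lies in $[\theta,1-\theta]$, it is negligible by Propositions \ref{prop:II} and \ref{prop:reg}.

Otherwise we argue as in \cite[Lemma 3.1]{Poly}. Adding a term less than $1-2\theta$ cannot carry a subsum across $[\theta,1-\theta]$. So the terms $u_i\ge1-2\theta$ have sum greater than $1-\theta$, and there are at least two of them. Any two have sum at least $2-4\theta>\theta$, and hence greater than $1-\theta$. They exceed $1/5$, so they belong to factors of type $r$, and Proposition \ref{prop:two} applies.

Thus $\sum w\Lambda r$ is negligible. Prime powers contribute $O(X^{3/2+o(1)})$, and the Prime Ideal Theorem gives $\sum\wB\Lambda r\sim\Sf I$.
\end{proof}

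\begin{proof}[Proof of the lower bound in Proposition \ref{prop:main} assuming Propositions \ref{prop:I}--\ref{prop:reg}]
We use a sieve weight of the kind introduced in \cite{FM}. Fix a small $\eta>0$, and consider only ideals $\nf$ of norm $\asymp X^3$ with no prime factor of norm less than $X^\eta$. Call $\nf$ \emph{good} if it has a divisor with norm in $[X^{13/10},X^{17/10}]$, and \emph{bad} otherwise. Let $H(\nf)$ be the sum of $\mu(\df)$ over those $\df\mid\nf$ with $N(\df)\le X^{3/2}$ which have at most one prime factor of norm $\ge X^{2/5}$.

Let $\nf$ be bad. If it has a prime factor $\pf$ of norm less than $X^{2/5}$, then the terms $\df$ and $\df\pf$ cancel, and $H(\nf)=0$. Otherwise
\[H(\nf)=1-\#\{\pf\mid\nf:N(\pf)\le X^{3/2}\}.\]
So $H=1$ on primes, and $H\le0$ on all other bad ideals. Hence
\begin{equation}\label{eq:sieve}
\sum_\pf\wA(\pf)\ge\sum_{\nf\text{ bad}}\wA H=\sum_{\nf\text{ bad}}\wB H+\sum_\nf wH-\sum_{\nf\text{ good}}wH.
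\end{equation}

In the second sum on the right we open $H$. We bound the condition on small prime factors from above and below by $r$ times sieve weights of level $X^{1/10}$, which sift the rough primes of norm less than $X^\eta$. Proposition \ref{prop:I} lets us replace $\wA$ by $\wB$ in these bounds. By Lemma \ref{lem:rough}(iii) and the Fundamental Lemma \cite[Lemma 6.8]{Opera}, for each $\df$ the two bounds differ by $O(e^{-1/(10\eta)}XY/(\eta N(\df)\log X))$. Summing over $\df$ gives
\[\sum_\nf wH\ll\eta^{-2}e^{-1/(10\eta)}\frac{XY}{\log X}.\]

Now write $\nf=\pf_1\cdots\pf_k$ with $N(\pf_i)=X^{v_i/10}$. By the Prime Ideal Theorem, the distribution of $(v_i)$ with weight $3\wB\log X/(\Sf I)$ converges weakly to
\begin{equation}\label{eq:measure}
\frac{30}{k!}\,\frac{dv_1\cdots dv_{k-1}}{v_1\cdots v_k}\quad\text{on}\quad v_1+\dots+v_k=30.
\end{equation}
Propositions \ref{prop:II} and \ref{prop:reg} show that $\wA$ and $\wB$ give the same mass, up to a negligible error, to each smooth dyadic box in which a subsum of the $v_i$ lies in $(13-\delta,17+\delta)$. Both weights are non-negative, so $\wA$ has the same limiting distribution on this open set. On good ideals $H$ is a bounded function of $(v_i)$ which is locally constant away from finitely many hyperplanes. So the last sum in \eqref{eq:sieve} is $o(XY/\log X)$.

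Finally, $\sum_{\text{bad}}\wB H=(1-J+o(1))\Sf I/(3\log X)$. Here $J$ is the sum over $k\ge2$ of the integrals of $\#\{i:v_i<13\}-1$ against \eqref{eq:measure}, over the region where every $v_i\ge4$ and no subsum lies in $[13,17]$. We check in the appendix that $J<0.982$. Taking $\eta$ small completes the proof.
\end{proof}

It remains to prove Propositions \ref{prop:I}--\ref{prop:two}.

\section{Type I sums}
\begin{lmm}\label{lem:I}
Let $q\le(\log X)^C$, and let $\psi$ be a function on $(\Z/q\Z)^2$ bounded by $1$. Let $\psi_0$ be its mean over the classes with $x^3+2y^3$ coprime to $q$. Let $\mathrm{Err}(\af)$ be the supremum of
\[\Bigl|\sum_{(x,y)\in\Lc_\af}r((x+y\omega))\psi(x,y)G\Bigl(\frac xX,\frac yY\Bigr)-\psi_0\Sf\Pi\frac{XY}{N(\af)}\iint G\Bigr|\]
over functions $G$ with $|G|,|\nabla G|\le1$, supported in a fixed compact subset of $(0,\infty)^2$. Then for $A\ll X^{1-\epsilon}Y$ we have
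\[\sum_{N(\af)\le A}r(\af)\tau(\af)^C\,\mathrm{Err}(\af)\ll_C XY\Ec.\]
\end{lmm}
\begin{proof}
By Lemma \ref{lem:rough} we may assume that $\af$ is primitive, and we may assume that $G$ is non-negative and Lipschitz. Let $Z(\af)$ be the length of a shortest non-zero vector of $\Lc_\af$ in the norm $\max(|x|/X,|y|/Y)$. Let $d$ have no prime factor above $z$. The sum of $G$ over the points of $\Lc_\af$ in one class modulo $qd$ is then
\[\frac{XY}{N(\af)q^2d^2}\iint G+O(1+Z(\af)^{-1}).\]
The proportion of classes modulo $p$ with $p\nmid x^3+2y^3$ is $(1-1/p)(1-(\nu_p-1)/p)$. So the Fundamental Lemma with level $X^{\epsilon/20}$ and the Prime Ideal Theorem give
\[\mathrm{Err}(\af)\ll\Ec^2XY/N(\af)+X^{\epsilon/5}(1+Z(\af)^{-1}).\]
For $Z\le1$ there are $O(ZX+Z^2XY)$ non-zero integer vectors of length at most $Z$, and each lies in $X^{o(1)}$ lattices $\Lc_\af$. Summing over dyadic values of $Z$, we get
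\[\sum_{N(\af)\le A}(1+Z(\af)^{-1})\ll X^{o(1)}\bigl(A+X+(AXY)^{1/2}\bigr)\ll X^{1-\epsilon/2+o(1)}Y.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:I}]
By Lemma \ref{lem:I} with $q=1$, the sum with $\wA$ is
\[\Sf\Pi\sum_\bfr\frac{b(\bfr)}{N(\bfr)}\int w_0(u)g\Bigl(\frac u{N(\bfr)}\Bigr)du+O(XY\Ec^{1/2}).\]
Lemma \ref{lem:rough}(iii) and partial summation give the same for $\wB$.
\end{proof}

\section{Type II Estimate: The $L^1$ Bounds}
Put $S(a,b)=\sum_{\af,\bfr}\wA(\af\bfr)a(\af)b(\bfr)$. As in \cite{HB} and \cite{May}, we subtract from $a$ an approximation which the Type I estimate can handle. This reduces Proposition \ref{prop:II} to the following statement.

\begin{prpstn}\label{prop:L2}
Let $a,b$ be sequences supported on primitive ideals, at scales satisfying \eqref{eq:range}. If either $a$ or $b$ is uniform, then $S(a,b)$ is negligible.
\end{prpstn}

\begin{proof}[Proof of Proposition \ref{prop:II} assuming Proposition \ref{prop:L2}]
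Let $R=\exp((\log X)^{1/10})$, and let $\varpi\ge0$ be smooth, supported in $[-1,1]$ and of integral $1$. Put
\[g(u)=\frac R{\Pi u}\sum_\af a(\af)\varpi\Bigl(R\log\frac u{N(\af)}\Bigr),\qquad\tilde a(\af)=g(N(\af))r(\af).\]
The sum has $O(A/R)$ terms, so H\"older's inequality shows that $\tilde a$ is a sequence at scale $A$. Also $u^jg^{(j)}(u)\ll_jR^{j+2}$, so $\sum w\,(\tilde a*b)$ is negligible by Proposition \ref{prop:I}.

If $|h(u)|+u|h'(u)|\le(\log X)^{O(1)}$, then Lemma \ref{lem:rough}(iii) gives
\begin{equation}\label{eq:match}
\sum_\af\tilde a(\af)h(N(\af))=\Pi\int gh+O(A\Ec)=\sum_\af a(\af)h(N(\af))+O(AR^{-1/2}).
\end{equation}
Hence $\sum\wB\,((a-\tilde a)*b)$ is negligible.

The sequence $\tilde a$ is regular. Indeed, we may replace $r$ by $\lambda*1$ with $\kappa=\epsilon$, and Lemma \ref{lem:rough}(iv) then bounds the non-principal terms of \eqref{eq:uniform} by $L^6AD^5X^{2\epsilon}\ll A^2X^{-\delta}$. Together with \eqref{eq:match} this shows that $a-\tilde a$ is uniform. By Lemma \ref{lem:rough} we may restrict $a-\tilde a$ and $b$ to primitive ideals. Then $S(a-\tilde a,b)$ is negligible by Proposition \ref{prop:L2}.
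\end{proof}

\section{Character sums over ideals}
\begin{proof}[Proof of Proposition \ref{prop:reg}]
The argument allows $f$ to be twisted by $N(\nf)^{is'}$ with $|s'|\le(\log X)^{O(1)}$. Let $\chi\in\Fc(L)$ be non-principal.

First suppose that $P\le A/D^3$. This includes the case $f_0=\mu r$. We claim that $\hat f(\chi,s)\ll_CP(\log X)^{-C}$. For primes this is Lemma \ref{lem:L}(ii). In the other cases $f_0\log N=\pm f_0*(\Lambda r)$. The function $\Lambda r$ is supported on norms above $z$, and there it agrees with $\Lambda$ on prime ideals of degree one. So the same lemma applies to the sum over this factor, and the claim follows by partial summation. Lemma \ref{lem:mean}, applied to $a'$, now gives the result.

Next suppose that $P>A/D^3$ and $f_0=r$. Replacing $r$ by $\lambda*1$, with $\kappa=\epsilon$, changes $f*a'$ only on exceptional ideals. Lemma \ref{lem:rough}(iv) and Lemma \ref{lem:mean} then bound the sum in \eqref{eq:uniform} by
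\[PD^2X^{2\epsilon}\cdot X^{o(1)}D^3A/P=AD^5X^{2\epsilon+o(1)}\ll A^2X^{-\delta}.\]

Finally suppose that $P>A/D^3$ and that $f$ is supported on primes. We may replace $f_0$ by $\Lambda r/\log N$, since this changes $f*a'$ on a proportion $O(P^{-1/2})$ of ideals. We apply \eqref{eq:HB}, make a smooth dyadic partition, and separate the variables by Mellin inversion. Each resulting convolution has a factor at a scale $\gg P^{1/20}$ to which one of the first two cases applies.
\end{proof}

\section{Some lattice estimates}
The next lemma is a version, for a general lattice, of the central step in \cite{HB}.

\begin{lmm}\label{lem:flag}
Let $E\ge1$, $\sigma\gg E^{12}\rho$ and $\Delta=\rho^2/\sigma\ge E$. Let $\Lc\subset\R^3$ be a lattice of determinant $\rho^{-3}$ whose non-zero vectors have length $\gg1/(E\rho)$, and put $\Lc'=(\rho\sigma)^{-1}\Lc^*$. Let $b$ be bounded by $1$ and supported on primitive vectors $v\in\Lc$ with $|v|\asymp1$. Then
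\[\sum_{\substack{u\in\Lc'\text{ primitive}\\|u|\asymp1}}\Bigl|\sum_{v\perp u}b(v)\Bigr|^2\ll\frac{\rho^6}{\Delta E}+\frac{E^5}\Delta\sum_\psi\int_{|\phi|\le E^2}\Bigl|\sum_vb(v)\psi(v)e(\phi\cdot v)\Bigr|^2d\phi,\]
where $\psi$ runs over the additive characters of $\Lc$ of order at most $E^{36}$.
\end{lmm}
\begin{proof}
The last minimum of $\Lc$ is $\ll E^2/\rho\ll1$. So there are $O(\rho^3)$ vectors $v$, and the non-zero vectors of $\Lc'$ have length $\gg1/(E^2\sigma)$. For each $v$ the plane lattice $\Lc'\cap v^\perp$ has determinant $\asymp\rho/\sigma^2$, so it has $O(E^2\sigma+\sigma^2/\rho)=O(\sigma^2/\rho)$ vectors of length $O(1)$. Hence
\begin{equation}\label{eq:pairs}
\#\{(u,v):\ u\in\Lc',\ |u|\ll1,\ b(v)\ne0,\ u\perp v\}\ll\rho^2\sigma^2=\rho^6/\Delta^2.
\end{equation}

Let $U\ge0$ be smooth, even, compactly supported away from $0$, and at least $1$ on the range of $u$. If $u$ is primitive and $v,v'\perp u$, then $\Delta\,v\times v'=\pm\det(v,v')u$, where the determinant is taken in a basis of $\Lc\cap u^\perp$. For each $j\ge1$ the condition $j\mid\det(v,v')$ is an equivalence relation on primitive vectors. So every inner sum in
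\[\sum_{u\text{ primitive}}\ \sum_{j\ge1}U(ju)\sum_{\substack{v,v'\perp u\\j\mid\det(v,v')}}b(v)\overline{b(v')}\]
is non-negative, and the terms with $j=1$ majorize the sum in the lemma. The terms with $v'=\pm v$ are bounded by \eqref{eq:pairs}. In the others $\pm u$ is determined by $v$ and $v'$, and we put $|\det(v,v')|=jd$. They contribute
\begin{equation}\label{eq:switch}
2\sum_{1\le d\ll\Delta}\ \sum_{v\sim_dv'}b(v)\overline{b(v')}\,U\Bigl(\frac{\Delta\,v\times v'}d\Bigr),
\end{equation}
where $v\sim_dv'$ means that $v$ and $v'$ are proportional modulo $d\Lc$. Given $d$, $v$ and $\Delta\,v\times v'/d$, the vector $v'$ is determined modulo $\Z v$, and so up to $O(1)$ choices. By \eqref{eq:pairs}, the terms with $d\le\Delta/E$ therefore contribute $O(\rho^6/\Delta E)$.

For $d>\Delta/E$ we multiply the last factor in \eqref{eq:switch} by fixed bump functions in $v$ and $v'$. Its Fourier transform is then $\ll k(\phi)k(\phi')$, where $k(\phi)=(1+|\phi|/E)^{-200}$. Put $S_\phi(\psi)=\sum_vb(v)\psi(v)e(\phi\cdot v)$. Each class of $\sim_d$ is a union of at most $d$ cosets of $d\Lc$. So by Cauchy--Schwarz and Parseval's identity these terms contribute
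\begin{equation}\label{eq:LS}
\ll E^3\int k(\phi)\,\frac{E^2}{\Delta^2}\sum_{d\ll\Delta}\ \sum_{\psi^d=1}|S_\phi(\psi)|^2\,d\phi.
\end{equation}

In a reduced basis of $\Lc$ the coordinates of $v$ are $O(M)$, where $M=E\rho\gg\Delta$, and $\psi$ is given by three fractions. Consider the $\psi$ whose first fraction has denominator $q>E^{12}$. Each such fraction occurs for $O(\Delta/q)$ values of $d$. We use Parseval's identity in the other two coordinates and the classical large sieve in the first. The contribution to the double sum in \eqref{eq:LS} is then
\[\ll M^2\Delta\Bigl(\frac M{E^{12}}+\Delta\Bigr)\rho^3\ll E^{-9}\Delta\rho^6.\]
This gives $O(\rho^6/\Delta E)$ in \eqref{eq:LS}, and the other two coordinates are treated in the same way. The remaining $O(E^{72})$ characters have order at most $E^{36}$, and each occurs $O(\Delta)$ times. For these the range $|\phi|>E^2$ is covered by the trivial bound $S_\phi\ll\rho^3$.
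\end{proof}

\section{Type II Estimate: The $L^2$ Bound}
\subsection{The shorter sequence is uniform}
\begin{proof}[Proof of Proposition \ref{prop:L2} when $b$ is uniform]
Let $E$ be a large power of $\log X$, and put $L=E^{36}$. We show that $S(a,b)\ll XYE^{-1/4}$.

Lemma \ref{lem:degree} and Cauchy--Schwarz give the trivial bound $S(a,b)\ll XY\|a\|_2\|b\|_2$. It remains true if $W$ is replaced by any bounded function supported on $x\ll X$, $y\ll Y$. So Mellin inversion removes the factor $W_1$, at the cost of twisting $a$ and $b$ by $N^{is}$ with $|s|\le E$. Next we discard the values of $a$ and $b$ larger than $E^{1/10}$. Let $C_0$ be a large absolute constant. All moments of $a$ and $b$ are bounded by powers of $\log X$, so the discarded parts have $\|\cdot\|_6\ll E^{-10C_0}$ once $E$ is large enough. By Lemma \ref{lem:mean} we may thus assume that
\begin{equation}\label{eq:assume}
|a|,|b|\le E^{1/10},\qquad\sup_{|s|\le E^{C_0}}\sum_{\chi\in\Fc(E^{C_0})}|\hat b(\chi,s)|^2\ll B^2E^{-C_0}.
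\end{equation}

Let $\Phi\ge0$ be smooth, supported in $[-1,1]^2$ and of integral $1$. Put
\[b_t(\beta)=b((\beta))\,\Phi(DLh_1,D^2Lh_2)\quad\text{if }\beta=N(\beta)^{1/3}e^{t+h}\text{ with }|h|_D\le1/L,\]
and $b_t(\beta)=0$ otherwise. Our sum is then
\begin{equation}\label{eq:local}
D^3L^2\int_\T\ \sum_{\substack{\alpha\beta=x+y\omega\\x>0}}a((\alpha))\,b_t(\beta)\,W_2(Dy/x)\,dt.
\end{equation}
Put $\xi=\alpha e^t=N(\beta)^{-1/3}(x+y\omega)e^{-h}$. By \eqref{eq:ring} we have $|e^{\pm h}-1|_D\ll1/L$. So on the support of \eqref{eq:local},
\begin{equation}\label{eq:alpha}
\xi_0\asymp A^{1/3},\qquad\xi_1\ll A^{1/3}/D,\qquad\xi_2\ll A^{1/3}/(D^2L).
\end{equation}
Conversely, \eqref{eq:alpha} and $\langle\alpha,\beta\rangle=0$ imply that $x\asymp X$, $y\ll Y$ and $Dy/x=D\xi_1/\xi_0+O(1/L)$. We may therefore impose \eqref{eq:alpha} and replace $W_2(Dy/x)$ by $W_2(D\xi_1/\xi_0)$, which does not depend on $\beta$. The error is $O(XYE^{1/5}/L)$.

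Now change coordinates by
\[\beta=B^{1/3}e^t\Bigl(v_0+\frac{v_1\omega}{DL}+\frac{v_2\omega^2}{D^2L}\Bigr),\qquad\alpha=A^{1/3}e^{-t}\Bigl(u_2+\frac{u_1\omega}D+\frac{u_0\omega^2}{D^2L}\Bigr),\]
and put $\rho^3=B/(D^3L^2)$ and $\sigma^3=A/(D^3L)$. Then $|u|,|v|\asymp1$ and $\langle\alpha,\beta\rangle=\rho\sigma\,u\cdot v$. The vectors $v$ lie in a lattice $\Lc_t$ of determinant $\rho^{-3}$. Since $\Oc$ is self-dual, the vectors $u$ lie in $(\rho\sigma)^{-1}\Lc_t^*$. From \eqref{eq:range} we have
\[\frac\sigma\rho=\Bigl(\frac{AL}B\Bigr)^{1/3}\gg E^{12},\qquad\Delta=\frac{\rho^2}\sigma\asymp\frac B{XDL}\gg\frac{X^\epsilon}L,\qquad D^3L^2\rho^2\sigma^2\asymp XY.\]

By Lemma \ref{lem:skew}, $\Lc_t$ has a non-zero vector shorter than $1/(E\rho)$ only on a set of measure $O(E^{-3})$. By H\"older's inequality, the integral over this set of the number of $\beta$ is $O(\rho^3E^{-9/5})$. By Lemma \ref{lem:degree} these $t$ contribute $O(XYE^{-8/5})$ to \eqref{eq:local}.

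For the other $t$ we apply Cauchy--Schwarz in $t$ and $\alpha$, and then Lemma \ref{lem:flag}. By Lemma \ref{lem:skew} the number of $\alpha$ has integral $O(\sigma^3)$. So the square of the contribution to \eqref{eq:local} is
\begin{equation}\label{eq:major}
\ll X^2Y^2\Bigl(E^{-3/5}+\frac{E^6}{\rho^6}\sum_\psi\int_{|\phi|\le E^2}\int\Bigl|\sum_\beta b_t(\beta)\psi(\beta)e(\phi\cdot v)\Bigr|^2dt\,d\phi\Bigr),
\end{equation}
where $t$ runs over a fundamental domain for $\Gamma$.

Each $\psi$ has period $q\Oc$ for some $q\le L$. Since $\beta$ is rough, we can expand $\psi$ in the characters $\chi_f$ modulo $q$. The factor $\Phi\,e(\phi\cdot v)$ is a function of $(N(\beta)/B,DLh_1,D^2Lh_2)$ which does not depend on $t$, and its derivatives of order $j$ are $O_j(E^{2j})$. We apply Mellin inversion in the first variable. We are left with functions of $t$ of the form $\sum_\beta b((\beta))\chi_f(\beta)N(\beta)^{is}\Psi(h)$, where $\Psi$ is supported on $|h|_D\le1/L$. Their Fourier coefficients are constant multiples of $\hat\Psi(m)\hat b(\chi,s)$, where $\chi$ runs over the characters with finite part $\chi_f$.

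By rapid decay and Lemma \ref{lem:mean}, the terms with $|s|>E^3$ or $\chi\notin\Fc(LE^3)$ save any power of $E$. So by Parseval's identity and \eqref{eq:assume}, the integral over $t$ in \eqref{eq:major} is
\[\ll E^{O(1)-C_0}D^{-6}B^2\ll E^{O(1)-C_0}\rho^6,\]
where the exponents $O(1)$ do not depend on $C_0$. Taking $C_0$ large completes the proof.
\end{proof}

\subsection{The longer sequence is uniform}
\begin{proof}[Proof of Proposition \ref{prop:L2} when $a$ is uniform]
Let $V\ge0$ be a cutoff with $V(N(\bfr)/B)\ge1$ on the support of $b$. For rough primitive $\bfr$ put
\[c(\bfr)=\frac B{XY}V\Bigl(\frac{N(\bfr)}B\Bigr)\sum_\af\wA(\af\bfr)\overline{a(\af)}.\]
Lemma \ref{lem:degree} and H\"older's inequality give $\|c\|_p\ll\|a\|_p$, so $c$ is a sequence at scale $B$. Cauchy--Schwarz gives $|S(a,b)|^2\le XY\|b\|_2^2\,S(a,c)$. By the previous case it suffices to show that $c$ is uniform.

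Let $L$ be a power of $\log X$, let $\chi\in\Fc(L)$ and $|s|\le L$, and write $\ell=x+y\omega=N(\ell)^{1/3}e^t$. Then
\[\hat c(\chi,s)=\frac B{XY}\sum_\af\overline{a(\af)\chi(\af)N(\af)^{is}}\sideset{}{'}\sum_{(x,y)\in\Lc_\af}W(x,y)V\Bigl(\frac{N(\ell)}{BN(\af)}\Bigr)\chi_f(\ell)e(m\cdot t)N(\ell)^{is},\]
where the dash means that $(\ell)/\af$ is rough and primitive. The coordinate $t_j$ is a smooth function of $y/x$ which vanishes to order $j$ at $0$. So $Dt_1$ and $D^2t_2$ have bounded derivatives in $(x/X,y/Y)$. On the support of $W$ we can therefore write
\[e(m\cdot t)N(\ell)^{is}=\int_{\R^2}k_{m,s}(\phi)\,e\Bigl(\frac{\phi_1x}X+\frac{\phi_2y}Y\Bigr)d\phi,\qquad k_{m,s}(\phi)\ll\Bigl(1+\frac{|\phi|}L\Bigr)^{-10}.\]
Hence
\begin{equation}\label{eq:dual}
\hat c(\chi,s)\ll\frac BA\int\Bigl(1+\frac{|\phi|}L\Bigr)^{-10}\bigl|\widehat{a\overline\theta}(\chi,s)\bigr|\,d\phi,
\end{equation}
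where
\[\theta(\af)=\frac A{XY}\sideset{}{'}\sum_{(x,y)\in\Lc_\af}W(x,y)V\Bigl(\frac{N(\ell)}{BN(\af)}\Bigr)\chi_f(\ell)\,e\Bigl(\frac{\phi_1x}X+\frac{\phi_2y}Y\Bigr).\]
The function $\theta$ depends on $\phi$ and $\chi_f$ but not on $m$, and it is bounded by Lemma \ref{lem:degree}. Since $A\ll X^{1-\epsilon}Y$, Lemmas \ref{lem:I} and \ref{lem:rough} show that on rough primitive ideals $\theta$ is a cutoff in $N(\af)/A$, uniformly in $\phi$, plus a bounded error with $\|\cdot\|_1\ll(1+|\phi|)\Ec$. So $a\overline\theta$ is uniform, with implied constant $O(1+|\phi|)$. There are $O(L^4)$ choices of $\chi_f$, so \eqref{eq:dual} and Minkowski's inequality show that $c$ is uniform.
\end{proof}

This completes the proof of Proposition \ref{prop:II}, and with it Theorem \ref{thm:B}.

\section{Sums with two smooth variables}
Put $F=XD$. We do not compute the main term in Proposition \ref{prop:two}. Instead we show that it does not change when length is moved from one smooth variable to the other.

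\begin{prpstn}\label{prop:shift}
Let $P_1,P_2,B\ll FX^{3\epsilon}$ with $P_1P_2B\asymp X^3$, and let $V_1,V_2$ be cutoffs. Let $b\ll X^{o(1)}$ be supported on ideals of norm $\asymp B$. Then
\[\sum_{\nf_1,\nf_2,\bfr}\wA(\nf_1\nf_2\bfr)V_1\Bigl(\frac{N(\nf_1)}{P_1}\Bigr)V_2\Bigl(\frac{N(\nf_2)}{P_2}\Bigr)b(\bfr)=\mathcal M+O\bigl(XY\cdot X^{-1/4+O(\epsilon)}D^{9/4}\bigr),\]
where $\mathcal M$ depends on $P_1$ and $P_2$ only through their product.
\end{prpstn}

\begin{proof}[Proof of Proposition \ref{prop:two} assuming Proposition \ref{prop:shift}]
In the sum with $\wA$, replace both factors $r$ by $\lambda*1$ with $\kappa=\epsilon$. For each pair $\ef_1,\ef_2$ in the support of $\lambda$, apply Proposition \ref{prop:shift} with scales $P_i/N(\ef_i)$, absorbing $\ef_1\ef_2$ into $\bfr$. Since $D\le X^{1/9-\delta}$, the sum changes negligibly when $(P_1,P_2)$ is replaced by $(FX^\epsilon,P_1P_2/FX^\epsilon)$. The same holds for the sum with $\wB$, by Lemma \ref{lem:rough}(iii) and a change of variables. After this replacement Proposition \ref{prop:I} applies.
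\end{proof}

For $U\ge1$, let $\Gc(q,U)$ be the set of characters modulo $q$ with $|m|\le U$ for which $\chi_f$ is trivial on rational integers.

\begin{lmm}\label{lem:meanq}
Let $q,U,P\le X^{O(1)}$ and $c(\nf)\ll X^{o(1)}$. Then
\[\sum_{\chi\in\Gc(q,U)}\Bigl|\sum_{N(\nf)\le P}\frac{c(\nf)\chi(\nf)}{N(\nf)^{1/2}}\Bigr|^2\ll X^{o(1)}(q^2U^2+P).\]
\end{lmm}
\begin{proof}
A rational factor $k$ of $\nf$ carries the summable weight $k^{-3/2}$. So by Minkowski's inequality we may assume that $\nf$ is primitive, with norm $\asymp S^3$. The $\chi$ are characters of the quotient of $(\Oc/q\Oc)^\times/(\Z/q\Z)^\times\times\R^2$ by $\Gamma$. Gallagher's argument on this compact group bounds the sum by $X^{o(1)}q^2U^2S^{-3}$ times a number of pairs. These are the pairs of primitive vectors $\alpha,\alpha'\in\Z^3$ of length $\asymp S$ which are proportional modulo $q$ and make an angle $O(1/U)$.

There are $O(S^3)$ pairs with $\alpha'=\pm\alpha$. For the others $\alpha\times\alpha'=kv$, where $v$ is primitive, $q\mid k$ and $0<k|v|\ll S^2/U$. Given $v$, there are $O(S^2/|v|)$ choices of $\alpha\perp v$, then $O(S^2/qU|v|)$ choices of $k$, and then $O(1)$ choices of $\alpha'$. Summing over $|v|\ll S^2/qU$ gives $O(S^6/q^2U^2)$ pairs.
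\end{proof}

\begin{lmm}\label{lem:fourth}
Let $q,U,P,1/P\le X^{O(1)}$ and $|s|\le U$. Let $\qf\mid q$, and let $V$ be a cutoff. Then
\[\Bigl(\sum_\chi\Bigl|\sum_\nf\chi(\nf)N(\nf)^{is}V\Bigl(\frac{N(\nf)}P\Bigr)\Bigr|^4\Bigr)^{1/4}\ll X^\epsilon\bigl((qUP)^{1/2}+(N(\qf)U^3)^{1/2}\bigr),\]
where $\chi$ runs over the non-principal members of $\Gc(q,U)$ whose conductor divides $\qf$.
\end{lmm}
\begin{proof}
Let $\chi^*$ be the primitive character inducing $\chi$. By M\"obius inversion it suffices to treat $\chi^*$, with $P$ divided by the norm of a divisor of $q$, and this only decreases the bound. The analytic conductor is $\ll\mathfrak C=N(\qf)U^3$. Apply Mellin inversion, move the contour far to the left, and use the functional equation. The dual terms with $N(\nf)>X^\epsilon\mathfrak C/P$ are smaller than any power of $X$. For the others move back to the critical line, where the gamma quotient has modulus $1$. Apart from that tail, the inner sum is therefore
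\[\ll P^{1/2}\int_\R\Bigl|\sum_{N(\nf)\le X^\epsilon\mathfrak C/P}\frac{\chi^*(\nf)}{N(\nf)^{1/2-is+is'}}\Bigr|\frac{ds'}{1+s'^2}.\]
We fix the part of $\nf$ composed of primes dividing $q$, for which there are $X^{o(1)}$ choices. On the rest $\chi^*=\chi$, and we apply Lemma \ref{lem:meanq} to the square of the sum.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:shift}]
Let $Q=Y^{1/2}$. Let $\varpi$ be smooth and supported in $[Q,2Q]$, with $\sum_d\varpi(d)=1$ and $\varpi^{(j)}\ll_jQ^{-1-j}$. By \cite{DFI}, for integers $|n|\le Y$ we have
\[\mathbf 1_{n=0}=\sum_{q\le2Q}c_q(n)\Delta_q(n),\qquad\Delta_q(n)=\sum_{d\ge1}\frac{\varpi(qd)-\varpi(|n|/qd)}{qd}\ll\frac1{Q^2}+\frac1{qQ+|n|},\]
where $c_q$ is Ramanujan's sum. The bound holds for real $n$ too. Let $W_3$ be a smooth function supported near $0$, with $W_3(0)=1$. For $\xi_0>0$ put
\[G_q(\xi)=W_1(N(\xi)/X^3)\,W_2(D\xi_1/\xi_0)\,W_3(\xi_2/Y)\,\Delta_q(\xi_2).\]
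Then
\begin{equation}\label{eq:delta}
\wA(\nf)=\sum_{q\le2Q}\ \sum_{(\ell)=\nf}c_q(\ell_2)G_q(\ell).
\end{equation}

We expand both factors in characters. In the coordinates $(\log N(\xi),t)$, the Fourier transform of $G_q$ satisfies
\[\hat G_q(s,m)\ll X^{-3}\int|G_q|\ll X^{-2}Y\log X.\]
Each derivative in $t$ costs a factor $O(X/qQ)$, and each derivative in $\log N(\xi)$ costs $O(1)$. So up to an error smaller than any power of $X$, we may restrict to $|s|\le X^\epsilon$ and $|m|\le U=2X^{1+\epsilon}/qQ$. Note that $q^2U^2=4FX^{2\epsilon}$.

Write $\bfr=\df_0\bfr'$ and $\nf_i=\df_i\nf_i'$, where the $\df_i$ are composed of primes dividing $q$ and the other factors are coprime to $q$. We sum over all such $\df_i$ of norm at most $X^3$, and there are $X^{o(1)}$ of these. Let $\df=\df_0\df_1\df_2=(\gamma)$ and $\qf=(q)/(\df,q)$. For $a$ coprime to $q$, the map $\ell'\mapsto e(a\langle\gamma,\ell'\rangle/q)$ is a primitive additive character modulo $\qf$, so its Gauss sums are at most $N(\qf)^{1/2}$ in size. Hence on $(\Oc/\qf)^\times$ the function $c_q((\gamma\ell')_2)$ is a combination of characters $\chi_f(\ell')$, with coefficients
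\[\ll q^{1+o(1)}N(\qf)^{-1/2}\le q^{-1/2+o(1)}\prod_{i=0}^2N((\df_i,q))^{1/2}.\]
This function is unchanged when $\ell'$ is multiplied by an integer coprime to $q$. So only $\chi_f$ which are trivial on the integers occur.

Now apply Poisson summation to the sum over units in \eqref{eq:delta}. The contribution of $q,\df_0,\df_1,\df_2$ becomes
\begin{equation}\label{eq:chars}
\int_{|s|\le X^\epsilon}\sum_\chi\alpha(\chi,s)T_0T_1T_2\,ds,\qquad\alpha(\chi,s)\ll\frac{X^{o(1)}Y}{X^2q^{1/2}}\prod_{i=0}^2N((\df_i,q))^{1/2}.
\end{equation}
Here $\chi\in\Gc(q,U)$ has conductor dividing $\qf$, the coefficients $\alpha(\chi,s)$ do not depend on $P_1$ or $P_2$, and
\[T_0=\sum_{\nf}b(\df_0\nf)\chi(\nf)N(\nf)^{is},\qquad T_i=\sum_\nf V_i\Bigl(\frac{N(\df_i\nf)}{P_i}\Bigr)\chi(\nf)N(\nf)^{is}\quad(i=1,2).\]
By Lemmas \ref{lem:meanq} and \ref{lem:fourth}, the sums over non-principal $\chi$ satisfy
\[\Bigl(\sum_\chi|T_0|^2\Bigr)^{1/2}\ll\frac{X^{O(\epsilon)}F}{N(\df_0)^{1/2}},\qquad\Bigl(\sum_\chi|T_i|^4\Bigr)^{1/4}\ll\frac{X^{O(\epsilon)}F^{3/4}}{N((\df_i,q))^{1/2}}.\]
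By H\"older's inequality these characters contribute $\ll X^{-2+O(\epsilon)}Yq^{-1/2}F^{5/2}$ to \eqref{eq:chars}.

For the principal character, moving the contour to the critical line gives
\[T_i=C_iP_i^{1+is}+O\bigl(X^{O(\epsilon)}(P_i/N(\df_i))^{1/2}\bigr),\]
where $C_i\ll1/N(\df_i)$ does not depend on $P_i$. Since $T_0\ll X^{O(\epsilon)}F/N(\df_0)$, the error terms are within the bound just obtained. The product of the two main terms depends on $P_1$ and $P_2$ only through $P_1P_2$, and we let $\mathcal M$ be its total contribution. Summing the errors over $q\le2Q$ gives
\[X^{-2+O(\epsilon)}Y\cdot Y^{1/4}(XD)^{5/2}=XY\cdot X^{-1/4+O(\epsilon)}D^{9/4}.\qedhere\]
\end{proof}

This completes the proof of Proposition \ref{prop:two}, and with it Theorem \ref{thm:A}.

\appendix
\section{The sieve integrals}
We show that $J<0.982$. The integrand vanishes when $k=2$, and the region is empty when $k\ge8$. The function $1/(v_1\cdots v_k)$ is convex, so its mean over a simplex is at most its mean over the vertices. Volumes are taken in the coordinates $v_1,\dots,v_{k-1}$.

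\emph{Three factors.} If some $v_i>17$, the contribution is
\[\int_8^{13}\frac{30\log(t/4-1)}{t(30-t)}\,dt\le\frac15\Bigl(9\log\frac94-5\Bigr)\log\frac{143}{68}<0.342.\]
Here we used Chebyshev's inequality for an increasing and a decreasing function. Otherwise we have the triangle whose vertices are the permutations of $(13,13,4)$. Cutting it into nine equal triangles gives the bound
\[10\cdot\frac{81}2\cdot\frac1{27}\Bigl(\frac3{676}+\frac{18}{910}+\frac6{1000}\Bigr)<0.454.\]

\emph{Four factors.} If some $v_i>17$, the contribution is at most $10\cdot\frac16\cdot\frac1{64\cdot17}<0.002$. Otherwise there are two cases. If the largest and smallest coordinates have sum above $17$, then up to order $v_1\le13$ and $v_1+v_i\ge17$ for $i>1$. This simplex has volume $125/12$. Its vertices are $(10.5,6.5,6.5,6.5)$ and three permutations of $(13,9,4,4)$, so it contributes at most
\[15\cdot\frac{125}{12}\cdot\frac14\Bigl(\frac1{2883}+\frac3{1872}\Bigr)<0.077.\]
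If that sum is below $13$, then up to order $v_4\ge4$ and $v_i+v_4\le13$ for $i<4$. This simplex has volume $1/12$. Its vertices are $(8.5,8.5,8.5,4.5)$ and three permutations of $(9,9,8,4)$, so it contributes at most $15/(12\cdot2592)<0.001$.

\emph{Five or more factors.} We integrate $k-1$ over the whole simplex $v_i\ge4$. For $k=5$ we cut it into five pieces at its centre, and get
\[\frac{10^4}{24}\cdot\frac15\Bigl(\frac4{3584}+\frac1{7776}\Bigr)<0.104.\]
For $k=6$ and $k=7$ we get
\[\frac5{24}\cdot\frac{6^5}{120}\cdot\frac1{10240}+\frac1{28}\cdot\frac{2^6}{720}\cdot\frac1{24576}<0.002.\]
The seven bounds add up to $0.982$.

\end{document}
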